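\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}

\title{Lattice packings of density $d^{3-o(1)}2^{-d}$\\ for all permutation-invariant norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^d$ be an origin-symmetric convex body invariant under permutations of the coordinates. We prove that $K$ has a lattice packing of density at least
$$d^{3-o(1)}2^{-d},$$
uniformly in $K$. Gargava, Gr\"obner and Simkin obtained $cd^2\log\log d\,2^{-d}$ for the Euclidean ball. The new bound covers the ball, the cross-polytope and every other $\ell_p$ ball. The proof uses lattices with $d^{1-o(1)}$ symmetries that fix a subspace of dimension $d^{1-o(1)}$, and it replaces the stochastic ellipsoid by a single shear.
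\end{abstract}

\section{Introduction}

For a convex body $K\subset\R^d$, let $\Delta^L(K)$ be the largest density of a lattice packing by translates of $K$, and write $\Delta_d^L$ when $K$ is a ball. We call $K$ \emph{symmetric} if $K=-K$ and $K$ is invariant under all permutations of the coordinates. Invariance under sign changes of individual coordinates is not required. Our main result raises the exponent in the lower bound for $\Delta_d^L$ in \cite{GGS} from $2$ to $3-o(1)$, and does so for all symmetric bodies at once.

\subsection{Previous results}

\begin{enumerate}
\item Venkatesh \cite{V} used lattices with a cyclic symmetry, for which a whole orbit of short vectors is a single obstacle. He proved $\Delta_d^L\gg d\log\log d\,2^{-d}$ for infinitely many $d$.
\item Klartag \cite{K} proved $\Delta_d^L\gg d^22^{-d}$ by using all the degrees of freedom of an ellipsoid. He conjectured the same bound for every origin-symmetric convex body.
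\item Abuya, Gargava and Zhao \cite{AGZ} combined these ideas to get $\Delta_d^L\gg d^2\log\log d\,2^{-d}$ infinitely often. Gargava, Gr\"obner and Simkin \cite{GGS} proved this for all large $d$ by gluing cyclotomic components.
\item Schmidt \cite{S} proved $\Delta^L(K)\gg d\,2^{-d}$ whenever $K=-K$. Schildkraut \cite{Sch} gained a factor $\log d$ for packings that need not be lattices. For $\ell_p$ balls with fixed $p>2$, Elkies, Odlyzko and Rush \cite{EOR} improved exponentially on $2^{-d}$. For $1\le p<2$ we know of no published lattice bound of larger order than Schmidt's; see also \cite{XG}.
\end{enumerate}

\subsection{Main theorem}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $d_0$ such that every symmetric convex body $K\subset\R^d$ with $d\ge d_0$ satisfies
$$\Delta^L(K)\ge d^{3-\varepsilon}2^{-d}.$$
\end{theorem}

A lattice packs a convex body $K$ exactly when its nonzero points avoid the interior of $K-K$. For the simplex $\operatorname{conv}(0,e_1,\dots,e_d)$ this difference body is symmetric and has volume $\binom{2d}{d}\vol K$. We therefore obtain the following.

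\begin{corollary}
For $d\ge d_0(\varepsilon)$, every $\ell_p$ ball with $1\le p\le\infty$ has a lattice packing of density at least $d^{3-\varepsilon}2^{-d}$, and every simplex has one of density at least $d^{7/2-\varepsilon}4^{-d}$.
\end{corollary}

We have not been able to remove the $\varepsilon$ or to pass the exponent $3$, even for the ball. The argument below cannot give a larger exponent, since it uses fewer than $d$ symmetries and fewer than $d^2$ deformation parameters.

\subsection{Proof strategy}

As in \cite{AGZ}, the gain is the order of a symmetry group $G$ times the number of $G$-invariant deformations. For the cyclic groups of \cite{AGZ,GGS}, the second factor falls almost as fast as the first grows. We use non-cyclic abelian groups of coordinate permutations that have order $d^{1-o(1)}$ and nevertheless have $d^{1-o(1)}$ orbits. About $d^2$ invariant deformations then survive.

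The price is a large family of invariant subspaces, any of which could contain too many short vectors. To control them we borrow three tools from \cite{GGS}: the mean-value formula for a prescribed support, the rescaling of components, and the tensorization of entropy. Hadamard's inequality takes the place of resultants. The Brascamp--Lieb inequality gives a matching bound for sections of any symmetric body. This occupies Sections 2 and 3.

Klartag's process relies on the contact conditions being linear in a quadratic form, which is special to ellipsoids. In Section 4 we instead attach to the lattice points in $K$ rank-one shears that push them out, and add these shears up. This is the outer-product rule for associative memories \cite{Ko}. The interference between different points is controlled by showing that they are $d^{1/2-o(1)}$-wise independent.

\subsection{A toy example}

Let $G=\mathbb F_q^2$ act by translation on the $q^2+q$ affine lines of the plane. Each nontrivial character occurs once in this permutation representation, as it does in the regular one, but the trivial character occurs $q+1$ times. Used alone this is a poor lattice, because it splits into $q+1$ small orthogonal pieces that invariant maps can hardly mix. We add a small proportion of orbits of this kind to many regular orbits, and let the multiplicities grow gradually over several primes.

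Throughout, $c,C$ and implied constants are positive and may depend on $\varepsilon$, but not on the body or the dimension. The dimension is assumed large.

\section{Permutation lattices and Haar averaging}

\subsection{Supports and their covolumes}

Let $G$ be an abelian group of odd order, and let $H_1,\dots,H_b$ be subgroups of its character group $\widehat G$, with repetitions allowed. Let $G$ permute the coordinates of $\R^n$, where $n=\sum_j|H_j|$, with orbits $G/H_j^\perp$. The multiplicity of a character $\chi$ is $r_\chi=\#\{j:\chi\in H_j\}$. The trivial character has multiplicity $r_1=b$.

A set $S\subseteq\widehat G$ is \emph{rational} if it is stable under Galois conjugation. The isotypic components in such a set span a rational subspace $V_S\subseteq\R^n$ of dimension $r(S)=\sum_{\chi\in S}r_\chi$. The \emph{support} of $x$ is the smallest rational $S$ with $x\in V_S$.

For a subgroup $H$, let $E_H(S)$ be the corresponding subspace for the single orbit $G/H^\perp$. Let $\kappa_H(S)$ be the logarithm of the covolume of the integer points in $E_H(S)$, and put
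$$\cH_H(S)=\frac{|S\cap H|}2\log\frac{|H|}{|S\cap H|}.$$
Both are $0$ if $S\cap H$ is empty. Thus $\log\covol(\Z^n\cap V_S)=\sum_j\kappa_{H_j}(S)$.

\begin{lemma}\label{had}
We have $\kappa_H(S)=\kappa_H(\widehat G\setminus S)$ and $\kappa_H(S)\ge\cH_H(S)$. If $S\cap H\ne\varnothing$ and $1\notin S$, then $\kappa_H(S)\ge\cH_H(S)+\frac12|H|^{-2}$.
\end{lemma}

\begin{proof}
A primitive sublattice of a unimodular lattice has the same covolume as its orthogonal complement. This gives the first claim.

For the others we may assume $S\subseteq H$. The dual of the lattice of integer points in $E_H(S)$ is generated by the projections $v_g$ of the basis vectors, and
$$\langle v_g,v_h\rangle=|H|^{-1}\sum_{\chi\in S}\chi(g-h).$$
Hadamard's inequality, applied to $|S|$ independent vectors $v_g$, gives $\kappa_H\ge\cH_H$.

If $1\notin S$, then $\sum_gv_g=0$, so two of the vectors have a negative cosine. This cosine lies in $|S|^{-1}\Z$, and it is not $-1$ because $|G|$ is odd. Including these two vectors in the independent set gains a factor $(1-|H|^{-2})^{1/2}$.
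\end{proof}

\subsection{The mean-value formula}

As a $G$-module, $\Q^n=\bigoplus_iK_i^{n_i}$, with one cyclotomic field $K_i$ for each Galois class of characters. Assume that all multiplicities $n_i$ are at least $2$. The group $\mathbf G=\prod_i\operatorname{SL}_{n_i}(K_i\otimes\R)$ acts on $\R^n$ and commutes with $G$. Let $\Gamma$ be the stabilizer of $\Z^n$ in $\mathbf G$, and let $h$ be Haar distributed in $\mathbf G/\Gamma$.

\begin{theorem}[{\cite[Appendix B]{GGS}}]\label{mean}
Let $L_0\subseteq\Z^n$ be a $\Gamma$-stable sublattice of finite index, and let $D$ be a bounded Borel set. For every nonempty rational $S$, the expected number of points of $hL_0\cap D$ with support $S$ is
$$\vol(D\cap V_S)/\covol(L_0\cap V_S).$$
\end{theorem}

\subsection{Facts from convex geometry}

Write $B_p$ for the unit $\ell_p$ ball and $\one=(1,\dots,1)$. An origin-symmetric convex body is \emph{isotropic} if it has volume one and scalar covariance $\sigma^2\mathrm{Id}$. A symmetric body can be made isotropic by scaling $\R\one$ and $\one^\perp$ separately, and it then remains symmetric. We use the following results; see \cite{BGVV} for the classical ones.

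\begin{enumerate}
\item[(F1)] An isotropic body $D\subset\R^n$ has $c\le\sigma\le C$ and $cB_2\subseteq D\subseteq CnB_2$. An even log-concave probability density on $\R^k$ with covariance at least $c\,\mathrm{Id}$ is bounded by $C^k$. In particular, central sections of $D$ of codimension $k$ have volume at most $C^k$. The upper bounds rest on the slicing theorem \cite{KL}.
\item[(F2)] If $y\in\R^k$ has an even log-concave law with covariance $\sigma^2\mathrm{Id}$, then $\E|y_i|\ge c\sigma$ and $\Pr\{|y_i|>s\sigma\}\le2e^{-cs}$. Moreover, $\Pr\{|y|>Cs\sigma\}\le e^{-s}$ for $s\ge\sqrt k$ \cite{P}.
\item[(F3)] (Rogers--Shephard.) For a convex body $D\subset\R^n$ and a $k$-dimensional subspace $E$, we have $\vol(P_{E^\perp}D)\vol(D\cap E)\le\binom nk\vol D$.
\item[(F4)] If every diagonal entry of the orthogonal projection onto $E\subseteq\R^n$ equals $\alpha>0$, then every integrable $f\ge0$ satisfies
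$$\int_E\prod_if(x_i)^\alpha\,dx\le\Big(\alpha^{-1/2}\int f\Big)^{\dim E}.$$
This is Ball's form of the Brascamp--Lieb inequality \cite{B}. It applies to $E_H(S)$ with $\alpha=|S\cap H|/|H|$.
\end{enumerate}

\begin{lemma}\label{incl}
Let $D\subset\R^n$ be symmetric and isotropic. Then $cB_\infty\cap\one^\perp\subseteq D$. Every $x\in D$, with mean coordinate $\bar x$, satisfies $\|x-\bar x\one\|_1\le Cn$.
\end{lemma}

\begin{proof}
Let $x\in D$ and $s=\|x-\bar x\one\|_1/n$. The sum of the $k$ largest entries of $x-\bar x\one$ is concave in $k$, vanishes at $0$ and $n$, and has maximum $ns/2$. It is therefore at least $\frac s2\min(k,n-k)$.

It follows that $x$ majorizes $\bar x\one+v$ for every $v\in\frac s2B_\infty\cap\one^\perp$. Thus $\bar x\one+v$ is a convex combination of permutations of $x$. Doing the same for $-x$ and averaging gives $\frac s2B_\infty\cap\one^\perp\subseteq D$.

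Since $D\supseteq cB_2$ has volume one, this forces $s\le C$. By (F2), the mean of $s$ over $D$ is at least $c$, which gives the first claim.
\end{proof}

\subsection{Sections of a symmetric body}

Suppose now that $H_1=\dots=H_r=\widehat G$. We call these orbits \emph{principal} and the others \emph{auxiliary}.

\begin{lemma}\label{sections}
Let $\eta^{-1}\ge\log n$ be an integer with $r\ge\eta^{-5}$ and $n-r|G|\le\eta n/\log n$. For every isotropic symmetric $D$ and every nonempty rational $S$,
$$\log\vol(D\cap V_S)\le\sum_j\cH_{H_j}(S)+\sum_{j>r}\ \sum_{\chi\in S\cap H_j}\log\frac{2n}{\eta|H_j|r_\chi}+C\eta\,r(S).$$
\end{lemma}

\begin{proof}
Put $D'=(D\cap\one^\perp)+[-1,1]\one$. The vector $\one$ lies either in $V_S$ or in $V_S^\perp$. Hence Brunn's theorem gives $\vol(D\cap V_S)\le Cn\vol(D'\cap V_S)$, and the factor $Cn$ is absorbed by the error term. By (F1) and Lemma \ref{incl},
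$$cB_\infty\subseteq D'\subseteq CnB_1,\qquad\vol D'\le Cn.$$
Let $D_0$ be the projection of $D'$ onto the $n_0=r|G|$ principal coordinates. Then $D'\subseteq D_0\times CnB_1$, and $\vol D_0\le e^{C\eta n}$ by (F3). The space $V_S$ splits in the same way, so we treat the two factors separately.

\emph{Principal coordinates.} Divide $[-\eta^{-2},\eta^{-2})$ into intervals $I_k$ of length $\eta$, and put $J=2\eta^{-3}+1$. Given $x\in D_0$, let $N_k$ count its coordinates in $I_k$, and let $N_*\le C\eta^2n$ count the remaining ones.

The permutations of the $\eta$-grid cube containing $x$ lie in $(1+C\eta)D_0$. The usual lower bound for a multinomial coefficient therefore gives
$$\eta^{n_0}(n+1)^{-J}\prod_k(n_0/N_k)^{N_k}\le e^{C\eta n}.$$
Let $f$ equal $(N_k+1)/(\eta n_0)$ on $I_k$, equal $n^{-3}$ on the rest of $[-Cn,Cn]$, and vanish elsewhere. Then $\int f\le1+C\eta$, and the last display gives $\prod_if(x_i)\ge e^{-C\eta n}$.

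As $x$ varies, at most $(n+1)^J\le e^{C\eta r}$ functions $f$ occur. Put $\alpha=|S|/|G|$ and $E=E_{\widehat G}(S)^r$. By (F4),
$$\vol(D_0\cap E)\le e^{C\eta\alpha n}\sum_f\int_E\prod_if(x_i)^\alpha\,dx\le\exp\big(r\cH_{\widehat G}(S)+C\eta r|S|\big).$$

\emph{Auxiliary coordinates.} Put $s_j=|S\cap H_j|$, $\alpha_j=s_j/|H_j|$ and $\beta=\eta\,r(S)/n$. The indicator of $CnB_1$ is at most $e^{\beta(Cn-\|x\|_1)}$. Applying (F4) on each orbit with $f(s)=e^{-\beta|s|/\alpha_j}$ bounds the volume of the auxiliary section by
$$e^{C\eta r(S)}\prod_{j>r,\ s_j>0}e^{\cH_{H_j}(S)}\Big(\frac{2n\,s_j}{\eta|H_j|\,r(S)}\Big)^{s_j}.$$
Finally, $r(S)/s_j$ is at least the arithmetic mean, and hence the geometric mean, of $r_\chi$ over $\chi\in S\cap H_j$.
\end{proof}

\section{Constructing the gluing data}

For a $G$-invariant lattice $L$, let $\pi$ be the orthogonal projection onto the fixed space of $G$. Call $x\in L$ \emph{regular} if its orbit has $|G|$ elements and $\pi x$ is a primitive vector of the lattice $\pi L$. In particular, a regular vector has $\pi x\neq0$. Section 4 uses the construction only through the following statement.

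\begin{theorem}\label{ensemble}
Fix $\varepsilon>0$. For every large $n$ there are a group $G$ of coordinate permutations with $n^{1-\varepsilon}\le|G|\le n$ and a random $G$-invariant lattice $L\subset\R^n$ of covolume one with the following property. Let $D$ be a symmetric convex body with $\vol D\le e^{|G|}$ whose circumradius is at most $n^4$ times its inradius. Then
$$\E\,|(L\setminus\{0\})\cap D|\le2\vol D+1.$$
Moreover, with probability $1-o(1)$, uniformly in $D$, every nonzero point of $L\cap D$ is regular.
\end{theorem}

For $s\ge32$ put
$$\theta_s=(32/s)^{1/10},\qquad\tau_s=s\theta_s\ge32.$$
Fix $t>32$ with $2\theta_t<\varepsilon$, and fix distinct odd primes $p_1,\dots,p_t$. Let
$$R=\lfloor n^{1/(t+2\tau_t)}\rfloor,\qquad\eta=R^{-6},$$
and let $q_i\asymp R$ be the largest power of $p_i$ not exceeding $R$. Take $G=A_1\times\dots\times A_t$, where $\widehat A_i$ is identified with the additive group of $\mathbb F_{q_i}$. Then $|G|\asymp R^t$, so $|G|\ge n^{1-\varepsilon}$ and $n/|G|\asymp R^{2\tau_t}$.

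\subsection{A strict inequality for the regular orbit}

For $\chi=(\chi_1,\dots,\chi_t)$ put
$$\mu(\chi)=\sum_i\mu_i(\chi_i),\qquad\mu_i(\chi_i)=\frac1{4q_i^2}\Big(\one_{\{\chi_i=1\}}-\frac1{q_i}\Big),$$
and write $\mu(S)=\sum_{\chi\in S}\mu(\chi)$. Note that $|\mu(\chi)|\le1$ and $\mu(\widehat G)=0$.

\begin{lemma}\label{strict}
Every rational $S$ satisfies
$$\kappa_{\widehat G}(S)+\mu(S)\ge\cH_{\widehat G}(S)+R^{-4}|S|\Big(1-\frac{|S|}{|G|}\Big).$$
\end{lemma}

\begin{proof}
First let $U\subseteq\widehat A_i$ be rational. The quantity $\kappa_{\widehat A_i}(U)+\mu_i(U)-\cH_{\widehat A_i}(U)$ vanishes if $U$ is empty or full. Otherwise it is at least $1/(4R^3)$ by Lemma \ref{had}. Indeed, $\mu_i(U)\ge1/(4q_i^3)$ if $1\in U$, while $\mu_i(U)\ge-1/(4q_i^2)$ if $1\notin U$.

For a character $\psi$ of $\prod_{k\ne i}A_k$, let $S_{i,\psi}\subseteq\widehat A_i$ be the fiber of $S$ over $\psi$. It is rational by the Chinese remainder theorem. We claim that
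$$\kappa_{\widehat G}(S)=\sum_{i,\psi}\kappa_{\widehat A_i}(S_{i,\psi}).$$
Let $e_S\in\Q[G]$ be the idempotent of $S$. Then $\exp(2\kappa_{\widehat G}(S))$ is the order of $e_S\Z[G]/(e_S\Z[G]\cap\Z[G])$, a group killed by $|G|$. To compute its $p_i$-part, tensor with the ring $\mathcal O$ obtained from $\Z_{p_i}$ by adjoining the roots of unity of order $\prod_{k\ne i}p_k$. This extension is unramified, so it preserves lengths. We have $\mathcal O[G]=\prod_\psi\mathcal O[A_i]$, and the components of $e_S$ are the idempotents of the fibers. This proves the claim.

Clearly $\mu(S)=\sum_{i,\psi}\mu_i(S_{i,\psi})$. Tensorization of entropy \cite[Chapter 4]{BLM}, applied to the indicator of $S$ as in \cite{GGS}, gives $\cH_{\widehat G}(S)\le\sum_{i,\psi}\cH_{\widehat A_i}(S_{i,\psi})$. By the Efron--Stein inequality for the same indicator, at least $4R^{-1}|S|(1-|S|/|G|)$ fibers are neither empty nor full. Each of them contributes at least $1/(4R^3)$.
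\end{proof}

\subsection{The auxiliary orbits}

Let $I\subseteq\{1,\dots,t\}$ have size $s>32$. For $i\in I$ choose an additive subgroup $U_{i,s}\subseteq\mathbb F_{q_i}$ of order $\asymp R^{\theta_s}$. The subgroups of \emph{type $I$} are
$$\prod_{i\in I}\xi_iU_{i,s}\times\prod_{i\notin I}\widehat A_i,\qquad\xi_i\in\mathbb F_{q_i}^\times.$$
For every $I$ and every choice of $(\xi_i)$, put $\lceil R^{-5\tau_s/4}n/|G|\rceil$ copies of this subgroup in the list. Type $I$ occupies $\asymp nR^{-\tau_s/4}$ coordinates.

Next add as many principal orbits as fit. Fill the remaining coordinates, fewer than $|G|$ in number, with copies of the trivial subgroup. These count as auxiliary and have no type. Then $r\asymp R^{2\tau_t}$ and $n-r|G|\ll nR^{-8}$, so Lemma \ref{sections} applies.

Each nonzero element of $\mathbb F_{q_i}$ lies in $\xi U_{i,s}$ for exactly $|U_{i,s}|-1$ values of $\xi$. Hence the contribution of type $I$ to $r_\chi$ is
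\begin{equation}\label{mult}
r_I(\chi)\asymp r\,R^{-\tau_s/4+z(1-\theta_s)},\qquad z=\#\{i\in I:\chi_i=1\}.
\end{equation}
Taking $s=z=t$ gives $b\gg|G|R^{3\tau_t/4}$, and so
\begin{equation}\label{bbig}
b\ge R|G|.
\end{equation}

For auxiliary $j$ and $\chi\in H_j$, define
$$\omega_{j,\chi}=2+\max\Big\{0,\log\frac n{\eta|H_j|r_\chi}\Big\}\le C\log R.$$
Call the pair $(j,\chi)$ \emph{deep} if $H_j$ has a type $I$ and $\chi_i=1$ for all $i\in I$. Call it \emph{shallow} otherwise. When $H_j$ has a type of size $s$, its deep characters form a subgroup of index $m_j\asymp R^{\tau_s}$.

\begin{lemma}\label{deep}
Deep pairs satisfy $\omega_{j,\chi}\le\frac12\log m_j-\log R$. Each $\chi$ belongs to $O(R^{-\theta_t/8}r_\chi)$ shallow pairs.
\end{lemma}

\begin{proof}
If $(j,\chi)$ is deep of type $I$, then $\chi$ lies in every subgroup of that type. Hence $|H_j|r_\chi\gg nR^{-\tau_s/4}$, and $\omega_{j,\chi}\le(6+\tau_s/4)\log R+C$. The first claim follows because $\tau_s\ge32$.

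Suppose next that $\chi_i\ne1$ for some $i\in I$. Removing $i$ from $I$ does not change $z$, and $z\le s-1$. Concavity of $s\mapsto\tau_s$ gives $\tau_s-\tau_{s-1}\ge\frac9{10}\theta_s$, or equivalently $(s-1)(\theta_{s-1}-\theta_s)\le\frac1{10}\theta_s$. So the removal raises the exponent in \eqref{mult} by at least
$$\tfrac9{40}\theta_s-\tfrac1{10}\theta_s=\tfrac18\theta_s.$$
For $s>33$ this gives $r_I(\chi)\ll R^{-\theta_t/8}r_{I\setminus\{i\}}(\chi)$. For $s=33$ it gives $r_I(\chi)\ll R^{-8}r$. There are boundedly many types, and the trivial subgroups are covered by \eqref{bbig}.
\end{proof}

\subsection{Suppression of proper supports}

Define $\lambda_\chi$ by
$$r_\chi\lambda_\chi=r\mu(\chi)+\sum_{j>r,\ \chi\in H_j}\omega_{j,\chi}-\gamma r_\chi,$$
where $\gamma$ is chosen so that $\sum_\chi r_\chi\lambda_\chi=0$. Then $0\le\gamma\le CR^{-8}\log R\le\eta$. The function $\lambda$ is constant on Galois classes. Let $\Phi$ multiply the $\chi$-component by $e^{\lambda_\chi}$, and set $L=\Phi h\Z^n$. This lattice is $G$-invariant and has covolume one.

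By Theorem \ref{mean}, the logarithm of the expected number of points of $L\cap D$ with support $S$ is
$$\mathcal L(S)=\log\vol(D\cap V_S)-\sum_j\kappa_{H_j}(S)-\sum_{\chi\in S}r_\chi\lambda_\chi.$$
Write $S^c=\widehat G\setminus S$, and call $S$ \emph{large} if $|S^c|<|G|/R$.

\begin{lemma}\label{suppress}
Let $D$ be symmetric and isotropic, and let $S\ne\varnothing$ be rational. If $S$ is not large, then $\mathcal L(S)\le-\frac12R^{-5}r(S)$. If $S$ is large, then $\mathcal L(S)\le-2r(S^c)$.
\end{lemma}

\begin{proof}
Suppose $S$ is not large. Combine Lemma \ref{sections} with Lemma \ref{strict} on the principal orbits and Lemma \ref{had} on the others. This gives
$$\mathcal L(S)\le C\eta\,r(S)-R^{-5}r|S|-\big(r(S)-r|S|\big),$$
which suffices since $\eta=R^{-6}$.

Suppose $S$ is large, and put $U=S^c$. By (F1) and Lemma \ref{had},
\begin{equation}\label{large}
\mathcal L(S)\le Cr(U)+\sum_{\chi\in U}r_\chi\lambda_\chi-\sum_j\cH_{H_j}(U).
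\end{equation}
A principal orbit has $\cH_{H_j}(U)\ge\frac12|U|\log R$. If $H_j$ has a type, consider the function equal to $m_j$ on its deep characters and to $1$ on the others. Its sum over $H_j$ is at most $2|H_j|$. Jensen's inequality for its logarithm on $U\cap H_j$ gives
$$\cH_{H_j}(U)\ge\tfrac12\#\{\chi\in U\cap H_j:(j,\chi)\text{ deep}\}\log m_j-|U\cap H_j|.$$

Now distribute the right side of \eqref{large} among the $r(U)$ pairs $(j,\chi)$ with $\chi\in U\cap H_j$. By Lemma \ref{deep}, principal and deep pairs each contribute at most $C-\frac12\log R$. Shallow pairs each contribute at most $C\log R$, and they form a proportion $O(R^{-\theta_t/8})$ of the total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ensemble}]
Put $W=\vol D$. Up to a scalar, $D$ is an isotropic body stretched along $\one$ by a factor between $n^{-6}$ and $n^6$. So the expected number of its points with support $S$ is at most $n^6W^{r(S)/n}e^{\mathcal L(S)}$, where $\mathcal L$ refers to the isotropic body. For $S=\widehat G$ the expected number is exactly $W$.

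We have $\log W\le n/r$, $r(S)\ge r|S|$ and $r\gg R^{64}$. By Lemma \ref{suppress}, the supports that are not large contribute at most
$$n^6\sum_{k\ge1}|G|^ke^{-R^{-5}rk/4}=o(1).$$
In the same way, the large proper supports contribute $o(W+1)$. This proves the first assertion. By \eqref{bbig}, the large supports with $r(S^c)\ge b/2$ contribute only $o\big((W+1)e^{-b/2}\big)=o(1)$.

It remains to treat irregular vectors whose support $S$ is large and has $r(S^c)<b/2$. Such an $S$ generates $\widehat G$, so these vectors have orbits of size $|G|$. They therefore lie in $\Phi hL_k$ for some $k\ge2$, where
$$L_k=\{x\in\Z^n:\pi x\in k\,\pi\Z^n\}.$$
This lattice is $\Gamma$-stable. More than $b/2$ of the $H_j$ are contained in $S$. Choosing one basis vector from each of these orbits gives vectors of $V_S$ that project to part of a basis of $\pi\Z^n$. Thus $L_k\cap V_S$ has index at least $k^{b/2}$ in $\Z^n\cap V_S$. By Theorem \ref{mean}, the expected number of these vectors in $D$ is at most $(2W+1)\sum_{k\ge2}k^{-b/2}=o(1)$.
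\end{proof}

\section{The shearing argument}

Fix $0<\varepsilon<1/100$, and let $K\subset\R^d$ be symmetric and isotropic. Put
$$M=d^\varepsilon,\quad a=\lfloor d/\sqrt M\rfloor,\quad m=\lfloor a/M^{24}\rfloor,\quad\ell=2(a+m),\quad n=d-\ell,$$
$$N=am/M^{26},\qquad T=\sqrt a/M^7,\qquad Q=d^{20}.$$

\subsection{Coordinates and a distance function}

Let $x\in\R^n$ denote the first $n$ coordinates. Group the others into $a+m$ pairs, and replace each pair by its sum and difference divided by $\sqrt2$. Call the sums $z\in\R^{a+m}$ and the differences $(y,u)\in\R^a\times\R^m$, and write $w=(z,y,u)$.

The body $K$ is invariant under sign changes of the coordinates of $y$ and $u$. It is also invariant under permutations of $y$ or of $u$, accompanied by the matching permutations of $z$. Our deformation will add a linear function of $y$ to $u$.

Let $h_{x,z,y}$ be the support function of the fiber $\{u:(x,z,y,u)\in K\}$, and put
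$$F_0(x,w)=\max_{|\nu|=1}\big(\langle\nu,u\rangle-h_{x,z,y}(\nu)\big),$$
with value $+\infty$ if the fiber is empty. This is the signed distance from $u$ to the fiber. It is convex in $(x,w)$, it is $1$-Lipschitz in $u$, and $K=\{F_0\le0\}$. Where $F_0$ is finite, the maximizer $\nu(x,w)$ is unique for almost every $u$. The sign symmetries give $\nu_iu_i\ge0$ for all $i$.

By Pr\'ekopa's theorem, $s\mapsto\log\vol\{F_0\le s\}$ is concave. Let $1/\rho$ be its right derivative at $0$, and put $F=F_0/\rho$. Then
\begin{equation}\label{growth}
\vol\{F\le s\}\le e^s\qquad(s\in\R).
\end{equation}
For $s\ge0$, (F1) places $\vol\{F_0\le s\}$ between $(1+cs/d)^m$ and $(1+Cs)^d$. Hence $d^{-2}\le\rho\le d$.

Put $\Psi=\min\{d^4,e^{-F/2},e^{-2F}\}$. This function is log-concave and is at least $1$ on $K$. Integration by parts in \eqref{growth} gives $\int\Psi\le3$. The normalized $y$-marginal of $\Psi$ therefore has covariance at least $c\,\mathrm{Id}$, and (F1) gives
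\begin{equation}\label{smallball}
\int_{|y|\le\sqrt a/M}\Psi\le(C/M)^a.
\end{equation}

\subsection{Selection of a lattice}

Apply Theorem \ref{ensemble} with $\varepsilon/4$, so that $\ell\log d=o(|G|)$. Put $V=N|G|$, and scale $L$ to covolume $1/(VQ^\ell)$. Let $K'$ be the projection of $K$ to $\R^n$. By (F3), $\vol(K')/\covol(L)\le d^{O(\ell)}\le e^{|G|}$.

Let $f(x)=\int\Psi(x,w)\,dw$, and let $f_1(x)$ be the same integral restricted to $|y|\le\sqrt a/M$. Both functions are even, log-concave, permutation invariant and supported in $K'$. Both are at most $d^{2\ell}$, and at least $d^{-\ell}$ on $cB_2$. By log-concavity, each is at least half its maximum on $d^{-2}B_2$.

Theorem \ref{ensemble} thus applies to their level sets below half the maximum. Integrating over those levels gives
$$\E\sum_{0\ne x\in L}f(x)\le4VQ^\ell\int f+d^{2\ell},$$
and the same bound holds for $f_1$. By \eqref{smallball} and Markov's inequality, we can fix $L$ such that all nonzero points of $L\cap K'$ are regular and
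\begin{equation}\label{selected}
Q^{-\ell}\sum_{0\ne x\in L}f(x)\le CV,\qquad Q^{-\ell}\sum_{0\ne x\in L}f_1(x)=o(1).
\end{equation}

We attach the last $\ell$ coordinates at random, as in classical proofs of the Minkowski--Hlawka theorem. Choose a uniformly random homomorphism $\beta:\pi L\to(\R/Q\Z)^\ell$, and put
$$\Lambda=\{(x,w):x\in L,\ w\equiv\beta(\pi x)\bmod Q\}.$$
This is a $G$-invariant lattice of covolume $1/V$. From now on all probabilities refer to $\beta$.

Among the vectors $\pi x$ with $0\ne x\in L\cap K'$, choose one from each pair $\pm\alpha$, and call these the \emph{classes}. For each class $\alpha$, let $\mathcal X_\alpha$ be a set of representatives for the $G$-orbits in $L\cap K'\cap\pi^{-1}(\alpha)$. Let $w_\alpha=(z_\alpha,y_\alpha,u_\alpha)\in[-Q/2,Q/2)^\ell$ represent $\beta(\alpha)$.

The $w_\alpha$ are uniform, and they are independent along any linearly independent set of classes. Since classes are primitive, the $w_\alpha$ are pairwise independent.

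The points $(x,w_\alpha)$ with $x\in\mathcal X_\alpha$ are the \emph{candidates}. Every orbit has $|G|$ elements, so \eqref{selected} gives
\begin{equation}\label{mass}
\E\sum_{\text{candidates}}\Psi\le CN,\qquad\E\,\#\{\text{candidates with }F\le j\}\le CNe^{2j}\quad(j\ge0).
\end{equation}
Call $y$ \emph{flat} if $\|y\|_\infty\le M$ and $|y|\ge\sqrt a/M$.

\begin{lemma}\label{typical}
With probability $1-o(1)$, every candidate with $F<\infty$ satisfies $F\ge-8\log d$ and $|y|\le M(\sqrt a+\max(F,0))$, and every candidate with $F\le2$ has $y$ flat.
\end{lemma}

\begin{proof}
If $F<-8\log d$, then $\Psi=d^4$. So \eqref{mass} gives the first claim. The lower bound on $|y|$ when $F\le2$ follows from the second part of \eqref{selected}.

For fixed $x$, consider the probability measure proportional to $\Psi(x,w)\,dw$. Its $y$-marginal is log-concave and invariant under signed permutations. By Lemma \ref{incl} it is supported in $\{\|y\|_1\le Cd\}$, so its coordinates have standard deviation at most $Cd/a\le C\sqrt M$.

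By (F2), this measure gives mass at most $2ae^{-c\sqrt M}$ to $\{\|y\|_\infty>M\}$. For each integer $j\ge1$, it gives mass at most $e^{-c\sqrt M(\sqrt a+j-1)}$ to $\{|y|>M(\sqrt a+j-1)\}$. Since $\Psi\ge e^{-2j}$ on $\{F\le j\}$, the remaining claims follow from \eqref{mass} by summing over $j$.
\end{proof}

\subsection{Independence of the classes}

Let $\cF$ be generated by all coordinates of $\beta$ except the one corresponding to the first coordinate $u_1$ of $u$. Say that $\alpha$ \emph{can reach} $s$ if $F(x,w)\le s$ for some $x\in\mathcal X_\alpha$ and some $w$ differing from $w_\alpha$ only in $u_1$. We call $\alpha$
\begin{itemize}
\item \emph{active} if $y_\alpha$ is flat and $\alpha$ can reach $2$;
\item \emph{visible} if $|y_\alpha|\le2M\sqrt a$ and $\alpha$ can reach $T$.
\end{itemize}
Both properties are $\cF$-measurable and invariant under sign changes of $y_\alpha$. Active classes are visible.

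If $\alpha$ can reach $s\le T$, then $F\le s+1$ on an interval of values of $u_1$ of length $2\rho$. Since $Q/\rho\le d^{22}$, \eqref{mass} gives
\begin{equation}\label{active}
\E\,\#\{\text{active classes}\}\le d^{25},\qquad\E\,\#\{\text{visible classes}\}\le d^{25}e^{2T}.
\end{equation}

\begin{lemma}\label{indep}
With probability $1-o(1)$, every set consisting of one visible class and at most $MT$ active classes is linearly independent.
\end{lemma}

\begin{proof}
Take a minimal dependent subset $\alpha_0,\dots,\alpha_j$ of such a set, together with its relation with coprime integer coefficients.

Suppose first that some coefficient $q$, say that of $\alpha_0$, has $|q|\ge2$. Given $w_{\alpha_1},\dots,w_{\alpha_j}$, the coordinates of $y_{\alpha_0}$ are independent, and each is uniform on $|q|$ equally spaced points modulo $Q$. So $\alpha_0$ is visible with conditional probability at most $(2/3)^a$.

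Nonzero vectors of $|G|\,\pi L\subseteq L$ are fixed by $G$. They are therefore irregular and lie outside $K'\supseteq cB_2$. Thus the classes form a $(c/d)$-separated subset of $CdB_2$, and at most $d^{3j}$ of them lie in the span of $\alpha_1,\dots,\alpha_j$. By \eqref{active}, the probability of a relation of this kind is at most
$$\sum_{j\le MT}j\,d^{28j}e^{2T}(2/3)^a=o(1).$$

Suppose next that all coefficients are $\pm1$. Then $\sum_i\pm y_{\alpha_i}$ vanishes modulo $Q$, and hence in $\R^a$. Apply Hoeffding's inequality to the signs of $y_\alpha$, using pairwise independence and \eqref{active}. With probability $1-o(1)$, every active $\alpha$ and every $\alpha'\ne\alpha$ satisfy
$$|\langle y_\alpha,y_{\alpha'}\rangle|\le\begin{cases}M^3\sqrt a&\text{if $\alpha'$ is active},\\ a/M^3&\text{if $\alpha'$ is visible}.\end{cases}$$
Indeed, the two failure probabilities are at most $2d^{50}e^{-M^2/2}$ and $2d^{50}e^{2T-a/(8M^{10})}$. Taking the inner product of the relation with $y_\alpha$ for an active member $\alpha$ now gives
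$$a/M^2\le MT\cdot M^3\sqrt a+a/M^3=2a/M^3,$$
which is false.
\end{proof}

\subsection{The shear}

Put $\phi(s)=2-s$ for $-8\log d\le s\le2$, and $\phi(s)=0$ otherwise. Then $\phi\le M$ and $\phi(F)^2\le C\Psi$. For each class define $p_\alpha\in\R^m$ by
$$(p_\alpha)_i=\operatorname{sgn}\big((u_\alpha)_i\big)\max_{x\in\mathcal X_\alpha}\phi\big(F(x,w_\alpha)\big)\,|\nu_i(x,w_\alpha)|,$$
where terms with $F=\infty$ are zero. The normals of a class all lie in the orthant of $u_\alpha$, so this one vector pushes all of its candidates outwards:
\begin{equation}\label{push}
\langle\nu(x,w_\alpha),p_\alpha\rangle\ge\phi\big(F(x,w_\alpha)\big).
\end{equation}
Also $\|p_\alpha\|_\infty\le M$, and $\sum_\alpha\E|p_\alpha|^2\le CN$ by \eqref{mass}.

Let $Z_\alpha=p_\alpha y_\alpha^{\mathsf T}/|y_\alpha|^2$ if $y_\alpha$ is flat, and $Z_\alpha=0$ otherwise. Define the $m\times a$ matrix
$$X=\sum_\alpha\big(Z_\alpha-\E[Z_\alpha\mid\cF]\big).$$
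Only active classes contribute. If $Z_\alpha\ne0$, then $|u_\alpha|\le Cd$. Hence
\begin{equation}\label{Zbounds}
\|Z_\alpha\|_{\rm HS}\le M^{-10},\qquad\Pr\{Z_\alpha\ne0\mid\cF\}\le Cd/Q,\qquad\sum_\alpha\Pr\{Z_\alpha\ne0\}\le CN.
\end{equation}

\begin{lemma}\label{var}
With probability $1-o(1)$, all unit vectors $\nu\in\R^m$ and all $y\in\R^a$ satisfy
\begin{equation}\label{variance}
\sum_\alpha\E\big[\langle\nu,Z_\alpha y\rangle^2\mid\cF\big]\le CM^{-20}|y|^2/a.
\end{equation}
Moreover, for a fixed unit vector $\nu$ and fixed $y$ with $|y|\le2M\sqrt a$,
\begin{equation}\label{tail}
\Pr\{|\langle\nu,Z_\alpha y\rangle|>1/M\}\le4e^{-MT/4}\Pr\{Z_\alpha\ne0\}.
\end{equation}
\end{lemma}

\begin{proof}
Condition on $z_\alpha$ and on the absolute values of the coordinates of $y_\alpha$ and $u_\alpha$. The signs of $y_\alpha$ and $p_\alpha$ are then independent and uniform. If $Z_\alpha\ne0$, Hoeffding's inequality gives
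$$|\langle\nu,p_\alpha\rangle|\le Ms,\qquad|\langle y_\alpha,y\rangle|\le Ms|y|,$$
except with probability $4e^{-s^2/2}$. Taking $s^2=MT/2$ proves \eqref{tail}.

Permutation symmetry gives $\E(p_\alpha)_i^2=\E|p_\alpha|^2/m$. Averaging over the signs therefore yields
$$\sum_\alpha\E\langle\nu,Z_\alpha y\rangle^2\le\frac{CN}m\cdot\frac{M^6|y|^2}{a^2}=CM^{-20}|y|^2/a.$$
The tensors $\E[Z_\alpha\otimes Z_\alpha\mid\cF]$ are pairwise independent. By \eqref{Zbounds}, their sum has variance at most $CdN/Q\le d^{-16}$ in the Hilbert--Schmidt norm. With probability $1-o(1)$ it is within $d^{-4}$ of its mean, and \eqref{variance} follows.
\end{proof}

Let $\mathcal G\in\cF$ be the event that \eqref{variance} and the conclusion of Lemma \ref{indep} both hold.

We use the following form of Bernstein's inequality. Let $k\ge\log d$ be an integer, and let $Y_\alpha$ be $2k$-wise independent centered random matrices with at most $d$ rows and columns. Suppose that $\|Y_\alpha\|_{\rm op}\le\delta$, and that $\sum\E Y_\alpha Y_\alpha^{\mathsf T}$ and $\sum\E Y_\alpha^{\mathsf T}Y_\alpha$ have norm at most $\delta^2$. Then $Y=\sum_\alpha Y_\alpha$ satisfies
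\begin{equation}\label{bern}
\E\|Y\|_{\rm op}^{2k}\le(C\delta k)^{2k}.
\end{equation}
Indeed, $\E\operatorname{Tr}(YY^{\mathsf T})^k$ is the same as for fully independent summands. For those, one integrates the bound $\Pr\{\|Y\|_{\rm op}\ge s\delta\}\le2d\,e^{-s^2/(2+2s/3)}$ of \cite[Theorem 1.6]{T}.

\begin{lemma}\label{noise}
With probability $1-o(1)$ we have $\|X\|_{\rm op}\le M^{-9}$, and every candidate $(x,w_\alpha)$ with $F\le T$ and $|y_\alpha|\le2M\sqrt a$ satisfies
$$\big|\langle\nu(x,w_\alpha),(X-Z_\alpha)y_\alpha\rangle\big|\le j/3,\qquad j=\max\{1,\lceil F(x,w_\alpha)\rceil\}.$$
\end{lemma}

\begin{proof}
Condition on $\cF$ within $\mathcal G$. The summands of $X$ are then $\lfloor MT\rfloor$-wise independent. By \eqref{Zbounds} and \eqref{variance}, the bound \eqref{bern} applies with $\delta=CM^{-10}$ and $k=\lceil\log d\rceil$. Markov's inequality gives the first claim.

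For the second, fix a candidate and condition only on a value of $w_\alpha$ as in the statement. This fixes $\nu=\nu(x,w_\alpha)$ and $j$, and makes $\alpha$ visible. For $\alpha'\ne\alpha$ put $\xi_{\alpha'}=\langle\nu,Z_{\alpha'}y_\alpha\rangle$, and let $\E'$ denote expectation given $\cF$ and $w_\alpha$.

Since $\alpha$ and $\alpha'$ are linearly independent, conditioning on $w_\alpha$ does not change the law of $Z_{\alpha'}$ given $\cF$. By \eqref{Zbounds}, the term $\E[Z_\alpha\mid\cF]$ is negligible. Hence
$$\langle\nu,(X-Z_\alpha)y_\alpha\rangle=\sum_{\alpha'\ne\alpha}(\xi_{\alpha'}-\E'\xi_{\alpha'})+o(1).$$
Split each $\xi_{\alpha'}$ into its part where $|\xi_{\alpha'}|>1/M$ and its part where $|\xi_{\alpha'}|\le1/M$.

By pairwise independence, \eqref{tail} and \eqref{Zbounds}, the large parts have total expected absolute value at most $CdNe^{-MT/4}$. Their centered sum therefore exceeds $1/8$ in absolute value with probability at most $d^4e^{-MT/4}\le d^{-10j}$.

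On $\mathcal G$, the small parts are $\lfloor MT\rfloor$-wise independent given $\cF$ and $w_\alpha$, because $\alpha$ is visible. Their total variance is at most $CM^{-18}$ by \eqref{variance}. Apply \eqref{bern} with $\delta=2/M$ and $k=j\lceil\log d\rceil$, noting that $2k\le MT$. Their centered sum exceeds $j/8$ in absolute value with probability at most $(C\log d/M)^{2k}\le d^{-10j}$.

By \eqref{mass}, the probability that $\mathcal G$ holds and some candidate fails is at most $\sum_{j\ge1}CNe^{2j}d^{-10j}=o(1)$.
\end{proof}

\subsection{Proof of the main theorem}

Fix $\beta$ satisfying Lemmas \ref{typical} and \ref{noise}, and let
$$\mathcal S(x,z,y,u)=(x,z,y,u+\rho Xy).$$
This map has determinant one and commutes with $G$. Suppose that $0\ne v=(x,w)\in\Lambda$ and $\mathcal Sv\in K$.

Then $x\in K'$, $F(v)<\infty$ and $\|w\|_\infty\le Cd^2<Q/2$. In particular $x\ne0$. After applying an element of $\pm G$, we may assume that $v=(x,w_\alpha)$ is a candidate. With $\nu=\nu(v)$, the definition of $F$ gives
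$$0\ge F(\mathcal Sv)\ge F(v)+\langle\nu,Xy_\alpha\rangle.$$

If $F(v)>T$, then $|y_\alpha|\le2M^8F(v)$ by Lemma \ref{typical}. Since $\|X\|_{\rm op}\le M^{-9}$, the right side is at least $(1-2/M)F(v)>0$.

If $F(v)\le T$, then $|y_\alpha|\le2M\sqrt a$. By Lemma \ref{typical} and \eqref{push},
$$F(v)+\langle\nu,Z_\alpha y_\alpha\rangle\ge\max\{2,F(v)\}\ge j/2,$$
with $j$ as in Lemma \ref{noise}. By that lemma, the right side is at least $j/6>0$.

Both cases are impossible, so $\mathcal S\Lambda\cap K=\{0\}$. The translates of $K/2$ by $\mathcal S\Lambda$ form a packing of density $V2^{-d}$, and
$$V=N|G|\gg d^2M^{-51}d^{1-\varepsilon/4}.$$
Thus $\Delta^L(K)\ge d^{3-52\varepsilon}2^{-d}$ for large $d$. Since $\Delta^L$ is invariant under linear maps and $\varepsilon$ is arbitrarily small, Theorem \ref{main} follows. \qed

\end{document}
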